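\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\dtr}{\operatorname{dtr}}
\newcommand{\trf}{\operatorname{trf}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator*{\avg}{avg}

\title{The Dennis trace and the Bass trace conjecture in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the image of the rationalized Dennis trace map
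$K_q(F[G])\otimes\Q\to\HH_q(F[G])$ for every group $G$, every field $F$ of
characteristic zero, and every degree $q$. In particular, the components at
conjugacy classes of infinite order vanish, and for torsion-free $G$ the image
is $H_q(G;\Q)$. The proof uses the Frobenius at large primes and a localization
theorem for the cyclic bar construction filtered by word length.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a group and let $R$ be a commutative ring. The Hochschild homology of
$R[G]$, which we always form relative to $R$, decomposes~\cite{burghelea} as
$$\HH_q(R[G])=\bigoplus_{[g]}H_q(Z_G(g);R),$$
where $[g]$ runs through the conjugacy classes and $Z_G(g)$ is the centralizer.
We write $\HH_q^{\fin}(R[G])$ for the sum of the terms with $g$ of finite order.
The Dennis trace map
$$\dtr\colon K_q(R[G])\longrightarrow\HH_q(R[G])$$
is, for $q=0$, the Hattori-Stallings rank. The Bass trace conjecture~\cite{bass}
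states that this rank is supported on the elements of finite order if $R=\C$,
and on the identity element if $R=\Z$. By a theorem of Linnell~\cite{linnell},
the first statement implies the second.

Berrick and Hesselholt~\cite{bh} derived Linnell's theorem from the Frobenius
operators of topological Hochschild homology. They deduced the conjecture for
$\Z[G]$ whenever each copy of $\Q$ in $G$ becomes central and nontrivial in a
quotient. The conjecture for $\C[G]$, and so for $\Z[G]$, has recently been
proved for all groups by OpenAI~\cite{openai}, as has its
$\ell^1$-analogue~\cite{openai1}. These results concern $K_0$. We prove the
corresponding statement in every degree.

\begin{lettertheorem}\label{A}
Let $G$ be a group and let $R$ be a reduced commutative $\Q$-algebra. For every
$q\geqslant0$, the image of $\dtr\colon K_q(R[G])\to\HH_q(R[G])$ is contained in
$\HH_q^{\fin}(R[G])$.
\end{lettertheorem}

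This statement fails for every non-reduced ring and for every field of positive
characteristic; see Section~\ref{s4}. Over a field $F$ of characteristic zero,
we can say exactly what the image is. Let $F_0\subseteq F$ be the largest
subfield that is an abelian extension of $\Q$. The group
$\hat\Z^\times=\operatorname{Gal}(\Q(\mu_\infty)/\Q)$ acts on $F_0$. It also
acts on $\HH_q^{\fin}(\Q[G])$, the element $s$ acting by the map $\psi_s$ that
carries the summand of $g$ to the summand of $g^s$ through the equality
$Z_G(g)=Z_G(g^s)$. We give the tensor product the diagonal action.

\begin{lettertheorem}\label{B}
Let $G$ be a group and let $F$ be a field of characteristic zero. For every
$q\geqslant0$, the image of $\dtr\colon K_q(F[G])\otimes\Q\to\HH_q(F[G])$ is
equal to
$$\big(\HH_q^{\fin}(\Q[G])\otimes_\Q F_0\big)^{\hat\Z^\times}.$$
In particular, if $G$ is torsion-free, then the image is $H_q(G;\Q)$.
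\end{lettertheorem}

That the image is at least this large is known from work of Matthey and of
L\"uck and Reich; see~\cite{lr}. For number fields, L\"uck and Reich also showed
that it is no larger, provided that the Farrell-Jones conjecture holds
rationally for $K_q(F[G])$. What is new here is that no hypothesis on $G$ is
needed. Theorem~\ref{B} also extends to all degrees the rationality theorems of
Zalesskii~\cite{zalesskii} and Bass~\cite{bass}. A different generalization of
the Bass conjecture, with values in periodic cyclic homology, is studied
in~\cite{jor}. For $q>0$, vanishing in periodic cyclic homology does not control
the Dennis trace, because $\HH_q\to\operatorname{HC}_q$ need not be injective.

The proof runs as follows. A class in $K_q$ with Dennis trace $y$ gives a tower
of classes in the equivariant homology of the free loop space of $BG$, the $m$th
of which is carried by loops of length $O(m)$. Modulo a prime $p$, and for $m$
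comparable to $p$, this class comes from the $C_p$-fixed loops, where it is the
Frobenius twist of $y$. We construct a neighborhood of the fixed loops near
whose boundary a low power of the Euler class vanishes. This allows us to follow
the part of the class lying in the neighborhood down to a value of $m$ that is
independent of $p$. There the neighborhood contains only loops whose holonomy
has finite order.

Reduction modulo large primes goes back to Zalesskii~\cite{zalesskii},
Formanek~\cite{formanek}, and Bass~\cite{bass}. The form of the Frobenius that
we use is that of~\cite{bhm} and~\cite{kaledin}. The use of cyclic homology
classes of high degree is due to Eckmann~\cite{eckmann}. The idea of playing the
merely exponential number of paths against the small sensitivity of averaged
distance functions appears in~\cite{openai}, where it leads to a vanishing
theorem with complex coefficients. We need a statement modulo $p$, and we obtain
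it from two standard probabilistic tools, Dudley's chaining and Maurey's random
rounding~\cite{vershynin}. No result of~\cite{openai,openai1} is used.

We write $\T$ for the circle group, $C_p$ for its subgroup of prime order $p$,
and $H_*^{\T}$ and $H_*^{C_p}$ for Borel homology. The generator
$u\in H^2(B\T;\Z)$ acts on both by cap product. The symbol $\avg$ denotes the
average over the indicated variable.

\section{The Dennis trace map}\label{s1}

In this section, we lift the Dennis trace to a tower of classes whose length
grows linearly, and we identify its reduction modulo $p$.

Let $N(G)[-]$ be the cyclic bar construction, with $N(G)[n]=G^{n+1}$, and let
$X=X(G)$ be its realization, so that $\HH_q(R[G])=H_q(X;R)$;
see~\cite[Chapter~7]{loday}. By a \emph{loop} with \emph{holonomy} $g$, we mean a
right continuous step function $\gamma\colon\R\to G$ such that
$\gamma(t+1)=g\gamma(t)$. The points of $X$ are the loops modulo left
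multiplication by $G$, and $\T$ acts by translation in $t$. Explicitly, the point
of the simplex $(g_0,\dots,g_n)$ with barycentric coordinates $(t_0,\dots,t_n)$
is the loop with holonomy $g_1\cdots g_ng_0$ that takes the values
$1,g_1,\dots,g_1\cdots g_n$ on consecutive subintervals of $[0,1)$ of lengths
$t_0,\dots,t_n$. The loops with a given holonomy form a copy of $EG$.

Let $\operatorname{Prob}(G)$ be the simplex of finitely supported probability
measures on $G$. We let $G$ act on itself by conjugation and define
$$Y=(G\times\operatorname{Prob}(G))/G,\qquad
\kappa\colon X\to Y,\quad
\kappa(\gamma)=\Big[g,\int_0^1\delta_{\gamma(t)}\,dt\Big].$$
Since $\operatorname{Prob}(G)$ is contractible and has finite stabilizers,
$\kappa$ is a rational homology isomorphism. On the components with $g$ of finite
order, the operator $\psi_s$ is induced by $[g,\mu]\mapsto[g^s,\mu]$.

Suppose that $G$ has a finite symmetric generating set $S$, and let
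$d(x,x')=|x^{-1}x'|$ be the word metric. The tuples with
$\sum|g_i|\leqslant L$ form a cyclic subset $N_L(G)[-]$. Its realization $X_L$ is
a finite complex. It consists of the loops whose jumps in one period have total
size at most $L$.

For a cyclic module $M[-]$, the realization of the associated
Eilenberg-Mac\,Lane spectra is a spectrum with $\T$-action. If $M[-]$ is the free
$R$-module on a cyclic set, then this is the $R$-homology spectrum of the
realization. Hence, a map between cyclic modules of this kind induces maps on
$H^\T_*$ and $H^{C_p}_*$ that commute with $u$ and with the transfer
$\trf\colon H_j^\T\to H_{j+1}^{C_p}$. Moreover, by~\cite[Section~1]{bhm},
$H_*^{C_p}$ is naturally the hyperhomology of $C_p$ with coefficients in the
edgewise subdivision, whose $n$-simplices are $M[p(n+1)-1]$. The fixed simplices
in the subdivision of $N(G)[-]$ are the $p$-fold repetitions $\Delta\sigma$ of
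the simplices $\sigma$ of $N(G)[-]$. The resulting homeomorphism
$\Delta\colon X_{L/p}\to(X_L)^{C_p}$ runs through a loop $p$ times.

Let $b_m\in H_{2m}(B\T;\Z)$ be dual to $u^m$, and let $e_m=\trf(b_m)$, which
generates $H_{2m+1}(C_p;\F_p)$. We have $ue_{m+1}=e_m$, and we choose signs so
that $\trf(z\otimes b_m)=z\otimes e_m$ for spaces with trivial action. Let $\F$ be
a field of characteristic $p$. If $C_p$ acts trivially on $Z$ and
$\xi\in H^{C_p}_{q+2m+1}(Z;\F)$, then we write
$$\langle\xi\rangle\in H_q(Z;\F)$$
for the coefficient of $e_m$ in the K\"unneth decomposition of $\xi$. Thus
$\langle u^j\xi\rangle=\langle\xi\rangle$ for $j\leqslant m$.

A group homomorphism $\alpha\colon\Gamma\to GL_n(R[G])$ gives a map of cyclic
modules
\begin{gather*}
f\colon R[N(\Gamma)[-]]\longrightarrow R[N(G)[-]],\\
f(a_0,\dots,a_j)=\sum_{i_0,\dots,i_j}\alpha(a_0)_{i_0i_1}\otimes
\alpha(a_1)_{i_1i_2}\otimes\dots\otimes\alpha(a_j)_{i_ji_0}.
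\end{gather*}
We regard $c\in H_q(\Gamma;\Z)$ as a class in the component of $X(\Gamma)$ with
trivial holonomy, and we set $y(\alpha,c)=f_*(c)\in\HH_q(R[G])$. For
$q\geqslant1$, the Dennis trace is the composition of the Hurewicz map
$K_q(R[G])\to H_q(GL(R[G]);\Z)$ with this
construction~\cite[Sections~8.4 and~11.4]{loday}. So every element of its image
has the form $y(\alpha,c)$ with $\Gamma$ finitely generated.

Given a ring homomorphism $R\to\F$ and a chain or homology class $y$ with
coefficients in $R$, we write $y^{(p)}$ for the result of mapping the coefficients
to $\F$ and raising them to the $p$th power.

\begin{prop}\label{tower}
Let $G$ and $\Gamma$ be finitely generated, and let $\alpha$ and $c$ be as above.
There exist a finite symmetric generating set of $G$, positive integers $E$ and
$N_0$, a lift $y\in H_q(X_E;R)$ of $y(\alpha,c)$, and classes
$$x_m\in H^\T_{q+2m}(X_{Em};R[1/N_0])\qquad(m\geqslant1)$$
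with the following properties.
\begin{enumerate}
\item[(i)] We have $ux_{m+1}=x_m$ in the homology of $X_{E(m+1)}$.
\item[(ii)] Let $R[1/N_0]\to\F$ be a homomorphism to a field of characteristic
$p$, and let $L\geqslant\max(Em,Ep)$. Then the image of $\trf(x_m)$ in
$H^{C_p}_{q+2m+1}(X_L;\F)$ comes from a class $\xi$ on $(X_L)^{C_p}$ with
$\langle\xi\rangle=\Delta_*y^{(p)}$.
\end{enumerate}
\end{prop}

\begin{proof}
We fix a finite symmetric generating set of $\Gamma$ and choose $S$ to contain
the supports of the entries of the corresponding matrices. Then $f$ maps
$R[N_L(\Gamma)[-]]$ to $R[N_L(G)[-]]$ for every $L$.

Let $\mathcal K\subseteq X(\Gamma)$ consist of the loops with trivial holonomy
whose image has diameter at most $D$. It is the realization of a cyclic subset.
We take $D\geqslant1$ so large that $c$ is represented by a cycle in this subset,
again denoted $c$, and we set $E=D(q+5)$. The class $y$ is that of the cycle
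$f(c)$. The subspace $\mathcal K_L=\mathcal K\cap X_L(\Gamma)$ contains the
$j$-skeleton of $\mathcal K$ if $L\geqslant D(j+1)$. Therefore, for
$L\geqslant Em$, the inclusion $\mathcal K_L\subseteq\mathcal K$ induces
isomorphisms on $H_j^\T$ and $H_j^{C_p}$ for $j\leqslant q+2m+1$.

The space $\kappa(\mathcal K)$ is the quotient by $\Gamma$ of the Rips complex of
subsets of diameter at most $D$. The space $\mathcal K$ is the quotient of the
simplicial set of ordered tuples that span a simplex of this complex. Before we
pass to quotients, the two have the same homology, and the stabilizers have
bounded order. Hence, for a suitable $N_0$, the $\T$-invariant map
$\mathcal K\to\kappa(\mathcal K)$ is an isomorphism on homology, and so on Borel
homology, with coefficients in any $\Z[1/N_0]$-module. Let
$c_m\in H^\T_{q+2m}(\mathcal K_{Em};\Z[1/N_0])$ be the unique class that maps to
$\kappa_*c\otimes b_m$, and put $x_m=f_*c_m$. Then~(i) holds by uniqueness.

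We turn to~(ii). The cycle $\Delta c$ lies in $\mathcal K_{Ep}$, and
$\kappa\Delta=\kappa$ on $\mathcal K$. So, again by uniqueness,
$\trf(c_m)=\Delta c\otimes e_m$ in $H_*^{C_p}(\mathcal K_L;\F)$. Let $C$ be the
chain complex over $\F$ of the edgewise subdivision of $N_L(G)[-]$, with the terms
of degree greater than $q$ omitted, and let $C'\subseteq C$ be spanned by the
fixed simplices. The class in~(ii) is the image of
$$f(\Delta c)\otimes e_m\in H_{q+2m+1}(C_p;C),$$
where $f(\Delta c)\in C_q$ is an invariant cycle. Since $C/C'$ consists of free
$\F[C_p]$-modules in degrees at most $q$, this element comes from a class $\xi$
with coefficients in $C'$. We project onto
$H_{2m+1}(C_p;C_q)=C_q'\otimes e_m$ and find that $\langle\xi\rangle$ is
represented by the part of $f(\Delta c)$ supported on fixed simplices.

To compute this part, we expand $f(\Delta\sigma)$ as a sum over cyclic sequences
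of matrix indices and elements of $G$. The group $C_p$ permutes the terms. A free
orbit of terms contributes zero to the coefficient of a fixed simplex. The fixed
terms are the $p$-fold repetitions of the terms of $f(\sigma)$, with their
coefficients raised to the $p$th power. As $c$ has integer coefficients, the part
in question is $\Delta f(c)^{(p)}$.
\end{proof}

\section{Nearly periodic loops}\label{s2}

In this section, we prove the localization theorem, Proposition~\ref{shell}. We
begin by showing that small covering numbers force a power of $u$ to vanish. The
statement is an equivariant relative of Gordon's escape theorem;
see~\cite[Chapter~9]{vershynin}.

\begin{lemma}\label{index}
Given $\Lambda\geqslant2$ and $0<\delta<1$, there exists $\varepsilon>0$ with the
following property. Let $N\geqslant4/\delta$ be an integer and $p$ a prime. Let
$V$ be a finite dimensional unitary representation of $C_p$ in which at most $N$
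distinct characters occur, none of them trivial. Let $Z$ be an invariant subset of
the unit sphere of $V$ which, for every $n\geqslant1$, is covered by at most
$\Lambda^{nN}$ sets of diameter at most $\varepsilon2^{-n}$. Then $u^k=0$ in
$H^*_{C_p}(Z;\F_p)$ for $k=\lceil\delta N\rceil$.
\end{lemma}

\begin{proof}
We rescale so that $\|z\|^2=8N$ on $Z$, and we write $z=\sum z_a$ for the
decomposition into the isotypical components $V_a$. For an index $\iota=(a,r)$
with $1\leqslant r\leqslant8N$, we define
$$\Theta_\iota(z)=\theta_r(\|z_a\|)\frac{z_a}{\|z_a\|},\qquad
\theta_r(t)=\min\big(1,(t/\sqrt r-1)_+\big).$$
This vector vanishes unless $r<\|z_a\|^2$, and it has norm one if
$r\leqslant\|z_a\|^2/4$. So, for $z\in Z$, at most $8N$ of these vectors are
nonzero, and at least $2N-N=N$ have norm one. The inequalities
$\sum_r\theta_r'(t)^2\leqslant4$ and $\sum_r\theta_r(t)^2\leqslant t^2$ bound the
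radial and tangential derivatives and give
$$\sum_\iota\|\Theta_\iota(z)-\Theta_\iota(z')\|^2\leqslant4\|z-z'\|^2.$$

Let $\omega_\iota\in V_a$ be independent standard complex Gaussian vectors, and let
$y_\iota(z)$ be the inner product of $\Theta_\iota(z)$ with $\omega_\iota$. We claim
that, with positive probability, there is no $z\in Z$ for which
$\max_\iota|y_\iota(z)|$ is attained at $k$ or more indices.

Granting this, let $m(z)$ be the $k$th largest of the numbers $|y_\iota(z)|$. The
map with coordinates $(|y_\iota|-m)_+\,y_\iota/|y_\iota|$ is a continuous
equivariant map from $Z$ to a sum of nontrivial characters. Its values are nonzero
and have fewer than $k$ nonzero coordinates. After normalization, it maps $Z$ to a
union of spheres of dimension less than $2k$ on which $C_p$ acts freely. Hence
$u^k=0$.

To prove the claim, let $Z_n\subseteq Z$ contain one point from each set of the
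$n$th cover. For fixed $z,z'\in Z$, we have
$y_\iota(z)-y_\iota(z')=\sigma_\iota\omega'_\iota$, where the $\omega'_\iota$ are
independent standard complex Gaussians, at most $16N$ of the $\sigma_\iota$ are
nonzero, and $\sum\sigma_\iota^2\leqslant4\|z-z'\|^2$. Since
$\mathbf E\exp(|\omega'_\iota|^2/2)=2$, the Cauchy-Schwarz and Markov inequalities
show that
$$\|y(z)-y(z')\|_1\leqslant2\sqrt{BnN}\,\|z-z'\|$$
fails with probability at most $2^{16N}\exp(-BnN/2)$. We choose $B=B(\Lambda)$ so
that, with probability at least $1/2$, it holds for all $n$ and all
$(z,z')\in Z_n\times Z_{n+1}$. In that event, we approximate a given $z\in Z$ by
points $z_n\in Z_n$ and sum over $n$ to get
$\|y(z)-y(z_1)\|_1\leqslant B'\varepsilon N$ with $B'=B'(\Lambda)$. We put
$s=2B'\varepsilon/\delta$ and assume that $25\sqrt s<1$. Then
$|y_\iota(z)-y_\iota(z_1)|\leqslant s$ for all but at most $k/2$ indices.

Suppose that the maximum of $|y_\iota(z)|$ is attained at $k$ indices. If it is at
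most $4\sqrt s$, then~(a) below holds, and otherwise~(b) holds.
\begin{enumerate}
\item[(a)] At least $k/2$ indices with $\|\Theta_\iota(z_1)\|=1$ have
$|y_\iota(z_1)|\leqslant5\sqrt s$.
\item[(b)] There are at least $k/2$ indices for which the numbers $|y_\iota(z_1)|$
are at least $3\sqrt s$ and differ from each other by at most $2s$.
\end{enumerate}
We fix $z_1$ and a set of $\lceil k/2\rceil$ indices with $\Theta_\iota(z_1)\ne0$;
there are at most $\Lambda^N2^{8N}$ choices. In~(a), the conditions are independent
and each has probability at most $25s$. For~(b), we note that the density at $x$ of
the modulus of a complex Gaussian of any variance $\sigma^2$ is
$(2x/\sigma^2)\exp(-x^2/\sigma^2)\leqslant1/x$. So, once the first value is given,
each further condition has probability at most $2\sqrt s$. As
$k/2-1\geqslant\delta N/4$, the probability that~(a) or~(b) holds for some
$z_1\in Z_1$ is at most $2\Lambda^N2^{8N}(25\sqrt s)^{\delta N/4}$. This is less
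than $1/2$ when $\varepsilon$ is small in terms of $\Lambda$ and $\delta$.
\end{proof}

We now fix a group $G$ with a finite symmetric generating set $S$, and an integer
$A\geqslant1$. Let $B(x,\rho)$ be the closed ball and $b(\rho)$ its cardinality. We
consider an integer $\rho\geqslant8A$, a prime $p>2b(\rho)^2$, and an integer
$1\leqslant L\leqslant Ap$. From now on, we rescale time so that loops in $X_L$
satisfy $\gamma(t+p)=g\gamma(t)$. Then $C_p$ is generated by the shift
$(T\gamma)(t)=\gamma(t+1)$, and
\begin{equation}\label{speed}
\avg_{t\in[0,p)}d(\gamma(t),\gamma(t+s))\leqslant sL/p\qquad(s\geqslant0).
\end{equation}

If $h^p=g$, then $\gamma^h(t)=h^{-\lfloor t\rfloor}\gamma(t)$ is periodic with
period $p$. We let $\mu(\gamma,h)\in\operatorname{Prob}(G)$ be its distribution and
note that $\mu(T\gamma,h)=h\mu(\gamma,h)$. We define
$$\Phi(\mu)=\sum_{x,x'}\mu(x)\mu(x')\min\big(1,d(x,x')/\rho\big),$$
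and we call $h$ a \emph{root} of $\gamma$ if $h^p=g$ and $\Phi(\mu(\gamma,h))<1/4$.

\begin{lemma}\label{root}
Let $h$ be a root of $\gamma\in X_L$ and let $\mu=\mu(\gamma,h)$.
\begin{enumerate}
\item[(i)] There exists $x$ in the support of $\mu$ with $\mu(B(x,\rho))>3/4$.
\item[(ii)] If $\mu(B(x,\rho))>2/3$, then $d(x,hx)\leqslant3\rho$. In particular,
some value $v$ of $\gamma$ on $[0,p)$ satisfies $d(v,hv)\leqslant3\rho$.
\item[(iii)] The loop $\gamma$ has no other root.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\mu$-average of $\mu(B(x,\rho))$ is at least $1-\Phi(\mu)$, which gives~(i).

In~(ii), both $\gamma^h(t)$ and $\gamma^h(t+1)$ lie in $B(x,\rho)$ for more than a
third of all $t$. By~\eqref{speed}, one such $t$ has
$$d(\gamma^h(t),h\gamma^h(t+1))=d(\gamma(t),\gamma(t+1))\leqslant3A.$$
So $d(x,hx)\leqslant2\rho+3A\leqslant3\rho$. The last assertion follows since the
point in~(i) has the form $h^{-j}v$.

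If $h'$ is also a root, then we choose balls $B$ and $B'$ for $h$ and $h'$ as
in~(i). For more than $p/2$ integers $j\in[0,p)$, there exists $t\in[j,j+1)$ with
$h^{-j}\gamma(t)\in B$ and $h'^{-j}\gamma(t)\in B'$, and then
$h^{-j}h'^j\in BB'^{-1}$. This set has at most $b(\rho)^2<p/2$ elements. It follows
that $h^i=h'^i$ for some $0<i<p$. Since also $h^p=h'^p$, we get $h=h'$.
\end{proof}

Let $U_L\subseteq X_L$ be the set of loops that have a root. It is open, and the
root is a locally constant function of the loop. By Lemma~\ref{root}~(ii), only
finitely many roots occur on each simplex. So the set of loops that have a root with
$\Phi(\mu(\gamma,h))\leqslant1/8$ is closed, and we let $W_L$ be its complement. Thus
$$X_L=U_L\cup W_L$$
is a $C_p$-invariant open cover, compatible with increasing $L$. We define a
continuous $C_p$-invariant map
$$\pi\colon U_L\longrightarrow Y,\qquad\pi(\gamma)=[h,\mu^\flat],$$
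where $\mu=\mu(\gamma,h)$ and $\mu^\flat$ is the probability measure proportional to
$\mu(x)(\mu(B(x,\rho))-2/3)_+$. The support of $\mu^\flat$ has diameter at most
$2\rho$, and $h$ moves its points by at most $3\rho$. Hence, the image of $\pi$ lies
in a compact subset $Y_\rho\subseteq Y$ that is \emph{independent of $p$ and $L$}.

A $C_p$-fixed loop satisfies $\gamma(t+1)=h\gamma(t)$ for some $h$. The support of
$\mu(\gamma,h)$ then has diameter at most $A$, so $h$ is a root and $\mu^\flat=\mu$.
This shows that
\begin{equation}\label{fixed}
(X_L)^{C_p}\subseteq U_L,\qquad\pi\circ\Delta=\kappa.
\end{equation}

\begin{prop}\label{shell}
Given $S$, $A$, and $0<\delta<1$, there exist $\rho$, $L_0$, and $p_0$ such that, for
all primes $p\geqslant p_0$, all $L_0\leqslant L\leqslant Ap$, and all
$k\geqslant\delta L$, we have $u^k=0$ in $H^*_{C_p}(U_L\cap W_L;\F_p)$.
\end{prop}

\begin{proof}
We choose constants in the following order. Let $\beta\geqslant1$ be an integer with
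$\sum_{v\in G}\exp(-(\beta-1)|v|)\leqslant2$, and put
$$\eta=1/200,\qquad J=12\beta/\eta^2,\qquad\Lambda=60(|S|+1).$$
The integer $\ell\geqslant A$ will be chosen in Step~5 in terms of these constants,
$A$, and $\delta$. We then put $\rho=1000\beta\ell$ and $\chi=(100\,b(2\rho))^{-2}$.
Finally, we take $L_0$ and $p_0$ large. Below, $\gamma\in U_L\cap W_L$ has root $h$,
and $\mu=\mu(\gamma,h)$.

\smallskip
\emph{Step 1: Smoothing.} We split the jumps of $\gamma$ into steps of size one and
add trivial steps. This gives a nondecreasing sequence $(\tau_i)_{i\in\Z}$ of times
and elements $\gamma_i\in G$ such that $\gamma=\gamma_i$ on $[\tau_i,\tau_{i+1})$ and
$$0\leqslant\tau_1\leqslant\tau_L<p,\quad\tau_{i+L}=\tau_i+p,\quad
\gamma_{i+L}=g\gamma_i,\quad d(\gamma_{i-1},\gamma_i)\leqslant1.$$
Let $w=\ell p/L\geqslant1$. For $j\in\Z$ and $v\in G$, we define
$$f_j(v)=\frac1w\int_j^{j+w}d(\gamma(t),v)\,dt,\qquad\nu_j=h^{-j}\nu(f_j),$$
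where $\nu(f)$ is the probability measure on $G$ proportional to $\exp(-\beta f)$.
The measure $\nu_j$ depends only on $j\in\Z/p$, it is continuous in $\gamma$ for the
$\ell^1$-norm, and $\nu_j(T\gamma)=h\nu_{j+1}(\gamma)$. Differentiation along the
segment from $f$ to $f'$ shows that
\begin{equation}\label{gibbs}
\|\nu(f)-\nu(f')\|_1\leqslant2\beta\|f-f'\|_\infty.
\end{equation}

Let $n_j$ be the number of $i$ with $j<\tau_i<j+w$. Then
$\avg_jn_j\leqslant(w+1)L/p\leqslant2\ell$. If $x=\gamma(t)$ with $t\in[j,j+1)$, then
$|f_j(v)-d(x,v)|\leqslant n_j$. So the $\nu(f_j)$-mean of $\exp d(x,v)$ is at most
$2\exp(2\beta n_j)$, and by Jensen's inequality, the mean of $d(x,v)$ is at most
$2\beta n_j+1$. Hence,
\begin{equation}\label{near}
\avg_{t\in[0,p)}\sum_v\nu_{\lfloor t\rfloor}(v)\,d(\gamma^h(t),v)
\leqslant5\beta\ell=\rho/200.
\end{equation}

We put $\bar\nu=\avg_j\nu_j$, and we define a probability measure $P$ on $(\Z/p)^2$
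and a unit vector $\Psi\in\ell^2((\Z/p)^2)$ by
$$P(i,j)=\frac1{p^2}\sum_v\frac{\nu_i(v)\nu_j(v)}{\bar\nu(v)},\qquad\Psi=\sqrt P.$$
These do not change when $\gamma$ is multiplied by an element of $G$. So $\Psi$ is a
continuous map on $U_L\cap W_L$, and it is equivariant for the diagonal shift on
$(\Z/p)^2$. The map $z\mapsto z\otimes z/\|z\|_1$ on positive vectors is
$3$-Lipschitz for the $\ell^1$-norms. Therefore, if $P'$ and $\Psi'$ are formed in
the same way from another family $(\nu'_j)$, then
\begin{equation}\label{lip}
\|\Psi-\Psi'\|^2\leqslant\|P-P'\|_1\leqslant3\avg_j\|\nu_j-\nu_j'\|_1.
\end{equation}

Let $\zeta=\exp(2\pi\sqrt{-1}/p)$. We write $\Psi=\sum_{|a|<p/2}\Psi_a$, where $T$
acts on $\Psi_a$ by $\zeta^a$, and we put $\hat\nu_a(v)=\avg_j\zeta^{-aj}\nu_j(v)$. We
consider the invariant open subsets
$$Z'=\{\,|\hat\nu_a(v)|>\chi\text{ for some $a\ne0$ and $v\in G$}\,\},\qquad
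Z''=\{\,\|\Psi-\Psi_0\|>\eta\,\}$$
of $U_L\cap W_L$.

\smallskip
\emph{Step 2: The sets $Z'$ and $Z''$ cover $U_L\cap W_L$.} Suppose that $\gamma$ lies
in neither. Let $\phi(i,j)$ be the average of
$\min(1,d(\gamma^h(t),\gamma^h(t'))/\rho)$ over $t\in[i,i+1)$ and $t'\in[j,j+1)$, so
that $\avg_{i,j}\phi(i,j)=\Phi(\mu)$. The triangle inequality through $v$
and~\eqref{near} give $\sum P\phi\leqslant1/100$. Let $\bar P=\avg_sT^sP$. Since
$\gamma\notin Z''$,
$$\|P-\bar P\|_1\leqslant2\avg_s\|\Psi-T^s\Psi\|\leqslant4\eta,$$
and so $\sum\bar P\phi\leqslant3/100$. On the other hand,
$$p^2\bar P(i,j)=\sum_v\Big(\bar\nu(v)+\frac1{\bar\nu(v)}\sum_{a\ne0}
|\hat\nu_a(v)|^2\zeta^{a(i-j)}\Big),$$
and the term for each $v$ is nonnegative. We have
$\sum_a|\hat\nu_a(v)|^2=\avg_j\nu_j(v)^2\leqslant\bar\nu(v)$. Since $\gamma\notin Z'$,
we also have $|\hat\nu_a(v)|^2\leqslant\chi\bar\nu(v)$ for $a\ne0$. By Parseval's
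identity, the second summand in the parentheses therefore has mean square at most
$\chi$ as $(i,j)$ varies. By Lemma~\ref{root}~(i) and~\eqref{near}, there is a ball
$B$ of radius $2\rho$ with $\bar\nu(B)\geqslant1/2$. Keeping only the terms with
$v\in B$, we obtain
$$\sum\bar P\phi\geqslant\Phi(\mu)/2-b(2\rho)\sqrt\chi=\Phi(\mu)/2-1/100.$$
Thus $\Phi(\mu)\leqslant8/100<1/8$, which contradicts $\gamma\in W_L$.

\smallskip
\emph{Step 3: The set $Z'$.} Since $\sum_{a,v}|\hat\nu_a(v)|^2\leqslant1$, at most
$M=\chi^{-2}$ pairs $(a,v)$ have $|\hat\nu_a(v)|>\chi$. For $a\ne0$, we choose an
integer $a'$ inverse to $a$ modulo $p$ and put
$$z_{a,v}=(|\hat\nu_a(v)|-\chi)_+\big(\hat\nu_a(v)/|\hat\nu_a(v)|\big)^{a'}.$$
Then $z_{a,v}(T\gamma)=\zeta z_{a,h^{-1}v}(\gamma)$. The power sums
$\sum_{a,v}z_{a,v}^r$ with $1\leqslant r\leqslant M$ are continuous functions on $Z'$,
and by Newton's identities, they have no common zero. So, for $p>M$, the set $Z'$ maps
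equivariantly to a sphere $S^{2M-1}$ with free action, and $u^M=0$ on $Z'$.

\smallskip
\emph{Step 4: High frequencies.} For an integer $s\geqslant0$, we have
$$\|f_{j+s}-f_j\|_\infty\leqslant\frac1w\int_j^{j+s}d(\gamma(t),\gamma(t+w))\,dt,$$
and by~\eqref{speed}, the average over $j$ of the right-hand side is at most $sL/p$.
As $\nu_j(T^s\gamma)=h^{-j}\nu(f_{j+s})$, it follows from~\eqref{gibbs}
and~\eqref{lip} that
$$\sum_a|1-\zeta^{as}|^2\|\Psi_a\|^2=\|T^s\Psi-\Psi\|^2\leqslant6\beta sL/p.$$
We average over the integers $0\leqslant s<p/(JL)$. For $JL<|a|<p/2$, summing the
geometric series gives $|\avg_s\zeta^{as}|\leqslant1/2$, and so
$\avg_s|1-\zeta^{as}|^2\geqslant1$. Hence
$\sum_{|a|>JL}\|\Psi_a\|^2\leqslant6\beta/J=\eta^2/2$. We conclude that
$$\Psi^\circ=\sum_{0<|a|\leqslant JL}\Psi_a$$
has norm at least $\eta/2$ on $Z''$.

\smallskip
\emph{Step 5: Covering numbers.} Let $n\geqslant1$. We round each of
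$\tau_1,\dots,\tau_L$ independently to one of the two adjacent multiples $\tau_i'$ of
$4^{-n}p/L$, in such a way that $\mathbf E\tau_i'=\tau_i$, and we put
$\tau'_{i+L}=\tau'_i+p$. With $H_j(\tau)=\min(1,(\tau-j)_+/w)$, we have
$$f_j(v)=\sum_id(\gamma_i,v)\big(H_j(\tau_{i+1})-H_j(\tau_i)\big).$$
We define $f'_j$ by the same formula with $\tau_i'$ in place of $\tau_i$; the
$\tau'_i$ need not be in order. We also put $\nu_j'=h^{-j}\nu(f'_j)$. Then
$$f_j'(v)-f_j(v)=\sum_i\big(d(\gamma_{i-1},v)-d(\gamma_i,v)\big)
\big(H_j(\tau_i')-H_j(\tau_i)\big),$$
and each term has absolute value at most $4^{-n}/\ell$.

The number of $i$ for which $\tau_i$ is within $p/L$ of $j$ or of $j+w$ is, on average
over $j$, at most $2(2p/L+1)L/p\leqslant6A$. By~\eqref{gibbs}, these terms change the
measure by at most $12\beta A4^{-n}/\ell$ on average.

Let $\epsilon_j(v)$ be the sum of the other terms. At most $n_j$ of them can be
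nonzero. They have mean zero, because $H_j$ is affine on the relevant intervals, and
they are independent if $L\geqslant\ell$, because then $w\leqslant p$. By Jensen's
inequality and Hoeffding's lemma, the expected relative entropy of $\nu(f_j)$ with
respect to $\nu(f_j+\epsilon_j)$ is
$$\mathbf E\log\sum_v\nu(f_j)(v)\exp(-\beta\epsilon_j(v))
\leqslant\frac{\beta^2n_j16^{-n}}{2\ell^2}.$$
By Pinsker's inequality, the expected $\ell^1$-distance between these two measures is
at most $\beta\sqrt{n_j}\,4^{-n}/\ell$. Since $\avg_jn_j\leqslant2\ell$, some rounding
satisfies
$$\avg_j\|\nu_j-\nu'_j\|_1\leqslant14\beta A\ell^{-1/2}4^{-n}.$$
By~\eqref{lip}, it has $\|\Psi-\Psi'\|\leqslant7(\beta A)^{1/2}\ell^{-1/4}2^{-n}$.

We now count the vectors $\Psi'$ that can occur. We may assume that $\gamma_0=1$, and
then there are at most $(|S|+1)^L$ sequences $(\gamma_i)$. For each of these,
Lemma~\ref{root}~(ii) leaves at most $(L+1)b(3\rho)$ possible roots, and this is at
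most $2^L$ when $L\geqslant L_0$. The times rounded downwards form a nondecreasing
sequence, so there are at most $2^L\binom{4^nL+L}{L}$ sequences $(\tau_i')$. The
product of these numbers is at most $\Lambda^{nL}$. We stress that $\Lambda$ does not
depend on $\ell$.

By Step~4, the image of $Z''$ under $\Psi^\circ/\|\Psi^\circ\|$ is therefore covered by
at most $\Lambda^{nL}$ sets of diameter at most
$56\eta^{-1}(\beta A)^{1/2}\ell^{-1/4}2^{-n}$. Let $\varepsilon$ be given by
Lemma~\ref{index} for $\Lambda$ and $\delta/(8J)$. We choose $\ell$ so that
$56\eta^{-1}(\beta A)^{1/2}\ell^{-1/4}\leqslant\varepsilon$. That lemma, with $N=2JL$,
now shows that $u^{\lceil\delta L/4\rceil}=0$ on $Z''$.

By Steps~2 and~3, the class $u^{M+\lceil\delta L/4\rceil}$ vanishes on $U_L\cap W_L$.
The exponent is at most $\delta L$ once $L_0$ is large.
\end{proof}

\section{Proofs of Theorems~\ref{A} and~\ref{B}}\label{s3}

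Both theorems follow by specialization from the next result. For
$\sigma\in\operatorname{Gal}(\bar\Q/\Q)$, we write $s(\sigma)\in\hat\Z^\times$ for the
value of the cyclotomic character.

\begin{prop}\label{main}
Let $G$ and $\Gamma$ be finitely generated groups, let
$\alpha\colon\Gamma\to GL_n(\bar\Q[G])$ be a homomorphism, and let
$c\in H_q(\Gamma;\Z)$. Then $y(\alpha,c)$ lies in $\HH_q^{\fin}(\bar\Q[G])$ and is
fixed by $\psi_{s(\sigma)}\otimes\sigma$ for every
$\sigma\in\operatorname{Gal}(\bar\Q/\Q)$.
\end{prop}

\begin{proof}
The map $\alpha$ is defined over a ring $R=\mathcal O_K[1/N]$, where $K$ is a finite
Galois extension of $\Q$. We are free to enlarge $K$ and $N$. We take $S$, $E$, $y$,
and $x_m$ from Proposition~\ref{tower} and assume that $N_0$ divides $N$. We apply
Proposition~\ref{shell} with $A=8E$ and $\delta=1/(8E)$, and we fix $m_0$ such that
$L_1=8Em_0\geqslant L_0$.

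Let $X^{\fin}\subseteq X_{L_1}$ be the open and closed set of loops whose holonomy has
finite order. Only finitely many conjugacy classes occur as holonomies in $X_{L_1}$, so
these orders have a common multiple $r$. We assume that $K$ contains the $r$th roots of
unity. For $\gamma\in X^{\fin}$, let $\bar\mu(\gamma)$ be the distribution of $\gamma$
over $r$ periods. It is invariant under $g$ and under translation in time. For
$s\in(\Z/r)^\times$, we obtain a $\T$-invariant map
$$\pi_s\colon X^{\fin}\longrightarrow Y,\qquad\pi_s(\gamma)=[g^{1/s},\bar\mu(\gamma)].$$
We fix a finite subcomplex $Y'\subseteq Y$ that contains $Y_\rho$, $\kappa(X_E)$, and
all points $[g^{1/s},\mu]$ with $\gamma\in X^{\fin}$ and $\mu$ supported on
$\gamma(\R)$. We assume that the homology of $Y'$ with coefficients in $\Z[1/N]$ is
free. None of these choices involves a prime $p$.

Now let $\mathfrak p$ be a maximal ideal of $R$ whose residue field $\F$ has large
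characteristic $p$, and write $\bar x_m$ for the reduction of $\trf(x_m)$. Let
$m_0\leqslant m\leqslant p$ and $L=8Em$. Then $u^m$ annihilates
$H_*^{C_p}(U_L\cap W_L;\F)$. By a \emph{local part} of a class $x$ on $X_L$, we mean a
class $\xi$ on $U_L$ such that $x-\xi$ comes from $W_L$. Since
$\bar x_{2m}=u^m\bar x_{3m}$ on $X_L$, the Mayer-Vietoris boundary of $\bar x_{2m}$
vanishes, and so $\bar x_{2m}$ has a local part $\xi_m$. Two local parts differ by a
class from $U_L\cap W_L$, which is killed by $u^m$. Therefore,
$$\lambda_m=\langle\pi_*\xi_m\rangle\in H_q(Y';\F)$$
is well defined.

If $2m\leqslant p$, then $u^{2m}\xi_{2m}$ and $\xi_m$ are both local parts of
$\bar x_{2m}$ on $X_{2L}$. They have degree $q+4m+1$ and agree after multiplication by
$u^{2m}$. Hence $\lambda_{2m}=\lambda_m$. We choose $m=2^im_0$ with $p/2<m\leqslant p$.
By Proposition~\ref{tower}~(ii) and~\eqref{fixed}, we may take $\xi_m$ to come from the
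fixed set, and we find that
\begin{equation}\label{top}
\lambda_{m_0}=\lambda_m=(\kappa_*y)^{(p)}.
\end{equation}

We next compute $\lambda_{m_0}$ in a way that does not depend on $p$. Suppose that
$\gamma\in X_{L_1}$ has a root $h$. The loop takes at most $L_1+1$ values on $[0,p)$. By
Lemma~\ref{root}~(i), for more than $3p/4$ integers $j\in[0,p)$, the element $h^{-j}$
carries one of these values into a fixed ball of radius $\rho$. Once
$3p/4>(L_1+1)b(\rho)$, this forces $h$ to have order less than $p$. Hence
$\gamma\in X^{\fin}$ and $h=g^{1/p}$, the exponent being read modulo $r$.

Conversely, let $\gamma\in X^{\fin}$. We cut each interval in $[0,p)$ on which $\gamma$
is constant into intervals of length $r$ and a remainder, and we see that
$$\|\mu(\gamma,g^{1/p})-\bar\mu(\gamma)\|_1\leqslant2r(L_1+1)/p.$$
It follows that the $\T$-invariant open sets
\begin{align*}
U'&=\{\gamma\in X^{\fin}\mid\Phi(\bar\mu(\gamma))<1/5\},\\
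W'&=X_{L_1}\smallsetminus\{\gamma\in X^{\fin}\mid\Phi(\bar\mu(\gamma))\leqslant1/6\},
\end{align*}
which cover $X_{L_1}$, satisfy $U'\subseteq U_{L_1}$ and $W'\subseteq W_{L_1}$ for all
large $p$. Moreover, on $U'$, the segment from $\mu^\flat$ to $\bar\mu$ defines a
$C_p$-invariant homotopy in $Y'$ from $\pi$ to $\pi_p$.

The function $\Phi\circ\bar\mu$ is a polynomial on each simplex of $X^{\fin}$. So
$U'\cap W'$ is a semialgebraic subset of a finite complex, and
$H^{2m_0}_\T(U'\cap W';\Z)$ is finitely generated. With coefficients in $\F_p$, the
restriction from $\T$ to $C_p$ is injective on Borel cohomology; this follows from the
Gysin sequence, whose Euler class is $pu=0$. By Proposition~\ref{shell}, the class
$u^{m_0}\in H^{2m_0}_\T(U'\cap W';\Z)$ is thus divisible by every large prime, and hence
is torsion. We enlarge $N$ so that its order is invertible in $R$.

The Mayer-Vietoris sequence now gives a class $\xi'\in H^\T_{q+4m_0}(U';R)$ such that
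$x_{2m_0}-\xi'$ comes from $W'$. Let $y_s\in H_q(Y';R)$ be the coefficient of
$b_{2m_0}$ in $\pi_{s*}\xi'$. The reduction of $\trf(\xi')$ is a local part of
$\bar x_{2m_0}$. So~\eqref{top} shows that, for all but finitely many $\mathfrak p$,
$$(\kappa_*y)^{(p)}\equiv y_s\pmod{\mathfrak p},\qquad
\text{where }s\equiv p\pmod r.$$

By Chebotarev's theorem, every $\sigma\in\operatorname{Gal}(K/\Q)$ is the Frobenius
element of infinitely many $\mathfrak p$, and for these $p\equiv s(\sigma)$ modulo $r$.
Hence $\sigma(\kappa_*y)-y_{s(\sigma)}$ vanishes modulo infinitely many maximal ideals.
As $H_q(Y';R)$ is a free $R$-module, this difference is zero. We pass to
$H_q(Y;\bar\Q)=\HH_q(\bar\Q[G])$, where $y_1$ lies in $\HH_q^{\fin}$ and
$y_s=\psi_s^{-1}y_1$. The case $\sigma=1$ gives $y(\alpha,c)=y_1$, and the general case
gives the asserted invariance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
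Suppose first that $q\geqslant1$. An element in the image of the Dennis trace has the
form $y=y(\alpha,c)$ with $\Gamma$ finitely generated. It comes from a finitely
generated subgroup of $G$ and a finitely generated subalgebra of $R$, so we may assume
that $G$ and $R$ are finitely generated. We expand
$y\in\HH_q(\Q[G])\otimes_\Q R$ in a basis of $\HH_q(\Q[G])$ adapted to the conjugacy
classes. By Proposition~\ref{main}, a coordinate at a class of infinite order is killed
by every homomorphism $R\to\bar\Q$. Since $R$ is reduced, this coordinate is zero by the
Nullstellensatz.

For $q=0$, let $e$ be an idempotent matrix over $R[G]$ and let $z$ generate an infinite
cyclic group. We consider the map
$$\partial\colon\HH_1(R[G\times\langle z\rangle])\longrightarrow\HH_0(R[G]),\qquad
\partial(a\otimes b)=\Big(a\,\frac{\partial b}{\partial z}\Big)\Big|_{z=1}.$$
On each summand, it is induced by the projection $Z_G(g)\times\langle z\rangle\to\Z$.
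So it preserves $\HH^{\fin}$ and commutes with the $\psi_s$. It takes the Dennis trace
of the invertible matrix $1-e+ez$ to the Hattori-Stallings rank of $e$. Thus the case
$q=0$ follows from the case $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We first show that every $y$ in the image of $K_q(F[G])$ lies in the stated subspace. As
in the preceding proof, we may assume that $q\geqslant1$, that $G$ is finitely
generated, and that $y=y(\alpha,c)$ is defined over a finitely generated $\Q$-subalgebra
$R\subseteq F$. By Theorem~\ref{A}, $y$ lies in $\HH_q^{\fin}$. By
Proposition~\ref{main}, every homomorphism $\varphi\colon R\to\bar\Q$ takes the
coordinates of $y$ into $\Q(\mu_\infty)$. A transcendental element of $R$ takes all but
finitely many values in $\bar\Q$ as $\varphi$ varies. So the coordinates are algebraic.
They generate a subfield of $R$, which any $\varphi$ embeds in $\Q(\mu_\infty)$. Hence
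they lie in $F_0$, and $y$ is $\hat\Z^\times$-invariant by Proposition~\ref{main}.

We recall the argument for the opposite inclusion; compare~\cite{lr}. For a finite
cyclic subgroup $C\subseteq G$, the multiplication $Z_G(C)\times C\to G$ induces a map
$$H_q(Z_G(C);\Q)\otimes_\Q F_0[C]\longrightarrow\HH_q^{\fin}(\Q[G])\otimes_\Q F_0.$$
These maps are $\hat\Z^\times$-equivariant and jointly surjective. Since all orbits are
finite, they are also jointly surjective on invariants. The Hattori-Stallings rank
embeds $K_0(F[C])\otimes\Q$ in $F_0[C]^{\hat\Z^\times}$, and both spaces have dimension
$\sum_{n\mid|C|}[F_0\cap\Q(\mu_n):\Q]$, so they are equal. Next, the composition of
Loday's assembly map $H_q(Z_G(C);\Q)\to K_q(F[Z_G(C)])\otimes\Q$ with the Dennis trace
is the inclusion of the summand of the identity element. The theorem follows, because
the Dennis trace is natural and commutes with the external product by $K_0(F[C])$.
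\end{proof}

\section{Further consequences}\label{s4}

We first return to the integral group ring.

\begin{cor}\label{integral}
Let $G$ be a group and let $x\in K_q(\Z[G])$. For every $g\in G$ of infinite order, the
component of $\dtr(x)$ in $H_q(Z_G(g);\Z)$ is a torsion element. If $G$ is torsion-free,
then the image of $K_q(\Z[G])\otimes\Q$ in $\HH_q(\Q[G])$ is equal to $H_q(G;\Q)$.
\end{cor}

\begin{proof}
This follows from Theorem~\ref{A} for $R=\Q$ and the fact that Loday's assembly map is
defined over $\Z$.
\end{proof}

For $q=0$, the groups $H_0(Z_G(g);\Z)$ are torsion-free, and Linnell's theorem rules out
the nontrivial elements of finite order. So we obtain a second proof, after~\cite{openai},
that the hypothesis of~\cite[Theorem~B]{bh} can be dropped. For $q>0$, L\"uck and
Reich~\cite{lr} deduce from the Farrell-Jones conjecture that the components of
$\dtr(x)$ at nontrivial elements of finite order are also torsion. We do not prove this,
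nor do we determine the torsion in the image of the integral Dennis trace. Our argument
discards finitely many primes for each $x$.

\begin{cor}
Let $F$ be a field of characteristic zero that contains all roots of unity. Then the
$F$-linear span of the image of the Dennis trace is $\HH_q^{\fin}(F[G])$. Consequently,
an $F$-linear Morita equivalence between $F[G]$ and $F[G']$ induces isomorphisms
$\HH_q^{\fin}(F[G])\cong\HH_q^{\fin}(F[G'])$ for all $q$.
\end{cor}

\begin{proof}
For a finite cyclic group $C$, the idempotents span $F[C]$. So the first statement
follows from Theorem~\ref{A} and the second half of the proof of Theorem~\ref{B}. The
second statement follows since the Dennis trace is Morita invariant.
\end{proof}

We end by showing that the hypotheses on $R$ in Theorem~\ref{A} are needed. In both
examples, $z$ has infinite order and $G$ is abelian. The map $\HH_1(R[G])\to R[G]$ given
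by $a\otimes b\mapsto az\,\partial b/\partial z$ then preserves the decomposition by
elements of $G$.

\begin{example}
Let $R$ contain an element $a\ne0$ with $a^2=0$, and let $G=\langle z\rangle$. The above
map takes the Dennis trace of the unit $1+az$ to $(1-az)az=az$. So the component at $z$
is nonzero.
\end{example}

\begin{example}
Let $R$ be a field of characteristic $p$, let $G=C_p\times\langle z\rangle$, and let $a$
be the sum of the elements of $C_p$. Then $a^2=0$, and the same calculation shows that
the Dennis trace of $1+az$ has a nonzero component at $z$.
\end{example}

\end{document}
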